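\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bfn}{\mathbf n}
\newcommand{\wh}{\widehat}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\ax}{\mathrm{ax}}
\newcommand{\ob}{\mathrm{ob}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The sharp Gevrey threshold for Landau damping on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

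\begin{document}
\maketitle

\begin{abstract}
We show that the Gevrey index $1/3$ is the exact threshold for the decay of the electric field in nonlinear Landau damping on $\bt^d$, $d\ge2$. For every $\gamma<1/3$ we construct perturbations of the Maxwellian, arbitrarily small in the Gevrey norm of index $\gamma$, whose electric field is stationary and nonzero from a finite time on. The result holds near general even analytic equilibria, and it covers the Vlasov-Poisson system, its screened version and the system with massless electrons.
\end{abstract}

\section{Introduction}

We are concerned with the large-time behaviour of the Vlasov-type systems
\begin{equation}\label{VP}
\left\{\begin{array}{l}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad (x,v)\in\bt^d\times\br^d,\\[2pt]
E=-\nabla U,\qquad -\Delta U+\beta U+h(U)=\rho-1,\qquad \rho=\int_{\br^d}f\,dv,\\[2pt]
f(0,x,v)=\mu(v)+f^0(x,v).
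\end{array}\right.
\end{equation}
The choice $\beta=h=0$ gives the Vlasov-Poisson system (VP), and $\beta=1$, $h=0$ gives its screened version. With $\beta=1$ and $h(U)=e^U-1-U$ one obtains the model for ions with massless electrons (VPME). As in \cite{GI}, $U$ is always the small solution of the elliptic equation. Our assumptions are the following.
\begin{itemize}
\item[(H1)] $\mu\ge0$, $\mu(-v)=\mu(v)$ and $\int\mu\,dv=1$.
\item[(H2)] $\mu$ is holomorphic in a strip around $\br^d$, and $|\mu(v)|\le C\langle\Re v\rangle^{-2d-1}$ there.
\item[(H3)] Either $\beta=h=0$, or $\beta>0$ and $h$ is real analytic near $0$ with $h(U)=O(U^2)$.
\end{itemize}

L. Landau \cite{Landau} and O. Penrose \cite{Penrose} found that the field of the linearized system decays when $\mu$ is stable. For the nonlinear (VP) system, decay was proved by C. Mouhot and C. Villani \cite{MV} for small analytic perturbations. Their study of plasma echoes \cite{GOM} also led them to predict that the critical Gevrey index is $\gamma=1/3$. J. Bedrossian, N. Masmoudi and C. Mouhot \cite{BMM} reached every $\gamma>1/3$, and E. Grenier, T. Nguyen and I. Rodnianski \cite{GNR} gave a shorter proof. A. Gagnebin and M. Iacobelli \cite{GI} obtained the same range for (VPME) and for general analytic couplings. The endpoint $\gamma=1/3$ for (VP) is due to A. Ionescu, B. Pausader, X. Wang and K. Widmayer \cite{IPWW}.

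It is natural to ask whether the field really fails to decay below this index. Z. Lin and C. Zeng \cite{LZ1,LZ2} showed that it does in $W^{s,p}$ with $s<1+1/p$, where the waves of Bernstein, Greene and Kruskal (BGK) \cite{BGK} accumulate at homogeneous equilibria. They also showed that this obstruction disappears in $H^s$, $s>3/2$. At higher regularity, J. Bedrossian \cite{Bed} produced arbitrarily long finite chains of echoes from small Sobolev data. C. Zillinger \cite{Zil} identified $1/3$ as a stability threshold for the linearization around an inhomogeneous background. Solutions with infinitely many echoes and a decaying field were built in \cite{GNR2}, and W. Zhao and R. Zi \cite{ZZ} proved norm inflation in the presence of weak collisions. The closest result to ours is due to Y. Luo \cite{Luo}. From data that miss the index $1/3$ only by a double logarithm, it gives a global solution whose profile is unbounded in $H^{1000}$. The field of that solution still tends to zero.

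These works on echoes concern the growth of norms or finite time intervals, and they leave the decay of the field open. We prove that for $d\ge2$ it fails in the whole range $\gamma<1/3$.

\subsection{Notation}

The torus $\bt^d=(\br/2\pi\bz)^d$ carries its normalized measure, and $\wh f(k,\eta)=\iint fe^{-ik\cdot x-i\eta\cdot v}dx\,dv$. The components of a frequency are written $k^{(i)},\eta^{(i)}$, and $(e_i)$ is the canonical basis. Gevrey regularity is measured by
\[
G[f](z)=\sum_{|j|\le d}\sum_{k\in\bz^d}\int_{\br^d}e^{2z\langle k,\eta\rangle^\gamma}|\partial_\eta^j\wh f(k,\eta)|^2\,d\eta .
\]
This is the generator function of \cite{GNR,GI} without its Sobolev weight, which can be absorbed by increasing $z$. We denote by $\cA_r$ the space of functions holomorphic in $\{|\Im x|,|\Im v|<r\}$, with the norm $\sup\langle\Re v\rangle^{2d+1}|f|$.

\subsection{Main result}

\begin{thm}\label{main}
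Let $d\ge2$ and assume (H1)--(H3). Let $\gamma\in(0,\frac13)$, $\lambda_1>0$ and $\varepsilon>0$. There is a real analytic $f^0$ of mean zero, with
\[
\mu+f^0>0,\qquad G[f^0](\lambda_1)\le\varepsilon,
\]
for which \eqref{VP} has a global smooth solution with the following property. There are a time $t_\infty<\infty$ and a field $E_\infty\not\equiv0$ such that
\[
E(t,x)=E_\infty(x)\qquad\text{for all }t\ge t_\infty .
\]
As $t\to\infty$, $f(t)$ converges weakly in $L^2(\bt^d\times\br^d)$ to a steady state whose field is $E_\infty$.
\end{thm}

Combined with \cite[Theorem 1.1]{IPWW}, this settles the question for (VP) near a Maxwellian when $d\ge2$: \emph{all sufficiently small perturbations of Gevrey index $\gamma$ are damped if and only if $\gamma\ge1/3$.} For (VPME), it shows that the number $1/3$ in \cite{GI} cannot be lowered.

\begin{rem}
Dimension one is not covered. The field $E_\infty$ is very small, and we give no lower bound for it. There is no conflict with \cite{LZ1,LZ2}, because filamentation drives $f(t)$ out of the Sobolev neighbourhoods considered there.
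\end{rem}

The construction has a large parameter $T$ and three steps.

\emph{Amplification.} A small wave with wave number $m$, the \emph{pump}, turns a field at wave number $k+m$ into a later and larger field at wave number $k$. A chain of almost $T^{1/3}$ such echoes amplifies a Gevrey-small \emph{seed} of velocity frequency $T$. We take $m$ large and $k\equiv1$ modulo $m$. This lets us control the nonlinear cascade even though it displaces particles by an amount of order almost one.

\emph{Loss of stability.} We run two cascades, in the directions $e_1$ and $e_2$, with frequencies $T/N$ and $T$. They act on a third wave, the \emph{reservoir}, and leave a homogeneous oscillation in the direction $\bfn=(1,N,0,\dots,0)$. If $N\ll T^{1/2}$, this oscillation can make the final state marginally stable for the wave vector $\bfn$.

\emph{Formation of a BGK wave.} We remove the frequencies $|k^{(2)}|\ge N$ from the final state and solve backwards in time. The change has size about $e^{-N}$ in a strip of width $1/T$, so it is Gevrey-small if $N\gg T^{\gamma/(1-\gamma)}$. The two conditions on $N$ are compatible exactly when $\gamma<1/3$. The marginal in the direction $\bfn$ is now homogeneous, and a BGK wave can be inserted in it.

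These constraints force the two cascades to overlap in time. The main difficulty is that the reservoir could then sustain echoes of its own, in oblique directions. Lemma \ref{oblique} rules this out by a counting argument.

Several ingredients come from earlier work. The combination of a low-frequency wave and a high-frequency seed is taken from \cite{MV,Bed}, and the use of waves with compact Fourier support from \cite{Zil}. Nonlinear echoes were controlled by power series in \cite{DM,GNR2,Luo}. Solutions with a prescribed final state appear in \cite{CM,IPWW}, and the bifurcation of BGK waves from marginal equilibria in \cite{HD,LZ1}.

Section \ref{sec2} fixes the parameters and contains three general lemmas. Section \ref{sec3} treats one linear cascade. Section \ref{sec4} treats the nonlinear problem and ends with the proof of Theorem \ref{main}.

\section{Technical Lemmas}\label{sec2}

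\subsection{Reductions and parameters}

Let $\omega(v)=c_d\langle v\rangle^{-2d-1}$ have unit mass. Replacing $\mu$ by $(1-\varepsilon')\mu+\varepsilon'\omega$ with $\varepsilon'$ small, we may assume $\mu\gtrsim\omega$. Fix $r_0\in(0,1)$ with $|\wh\mu(\eta)|\lesssim e^{-4r_0|\eta|}$.

Let $K$ be a positive integer. If $f$ solves the system with $-K^2\Delta$ in place of $-\Delta$, then $f(1+Kt,Kx,v)$ solves \eqref{VP}. Since $\lambda_1$ and $\varepsilon$ are arbitrary, it suffices to treat one value of $K$, with initial time $t=1$.

We also remove the mean of $U$. If $\beta>0$ and $U$ is small with mean zero, there is a unique small constant $\bar U$ for which $h_*(U):=h(U+\bar U)+\beta\bar U$ has mean zero. By the analytic implicit function theorem, $\wh{h_*(U)}_k$ is a sum of monomials $\wh U_{l_1}\cdots\wh U_{l_n}$ with $n\ge2$, $\sum l_j=k$ and real coefficients $O(C^n)$. If $\beta=0$ we put $h_*=0$. The profile $g(t,x,v)=f(t,x+tv,v)$ then has to solve
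\begin{gather}
\partial_t\wh g(t,k,\eta)=-\sum_{l}l\cdot(\eta-kt)\,\wh U_l(t)\,\wh g(t,k-l,\eta-lt),\label{vlasov}\\
D_k\wh U_k(t)+\wh{h_*(U)}_k(t)=\wh g(t,k,kt),\qquad D_k=\beta+K^2|k|^2,\quad k\ne0.\label{poisson}
\end{gather}
All our profiles and potentials are real and even, so their Fourier transforms are real and even. They depend on $x$ only through $(x_1,x_2)$. When computing densities we may therefore take $k\in\bz^2$ and $\eta\in\br^2$.

Fix $\delta\in(0,\frac1{100})$ with $\gamma<\frac13-8\delta$, and integers $m\ge10^5/\delta$ and $p\ge200/\delta$. Take an even Schwartz function $\chi_1$ on $\br$ with $0\le\chi_1\le\chi_1(0)=1$ and Fourier support in $[-\frac1{2p},\frac1{2p}]$. Put $\chi=1-(1-\chi_1)^p$ and $\fp=\wh\chi/2\pi$. Then $\fp$ is supported in $[-\frac12,\frac12]$, it has integral one, and its moments of order $1,\dots,p$ vanish. Since $|\chi|\le1$, its convolution powers satisfy
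\begin{equation}\label{powers}
\|\fp^{*r}\|_{L^1}\lesssim\|\chi^r\|_{L^2}^{1/2}\|(\chi^r)'\|_{L^2}^{1/2}\lesssim\sqrt r .
\end{equation}
Fix also $\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$ and $\psi(0)>0$.

Next $K$ is fixed, large in terms of all these data. Finally an integer $N$ tends to infinity. Implicit constants do not depend on $K$ or $N$, and all statements are for $N$ large. Define $T$ by $N=T^{1/2-\delta}$, and set
\begin{gather*}
L=\log T,\qquad T_1=T/N=T^{1/2+\delta},\qquad T_2=T,\qquad J_i=\lfloor T_i^{1/3-8\delta}\rfloor,\qquad \alpha=200L/m,\\
a=T^{-9\delta},\qquad\theta=T^{-\delta/4},\qquad\vartheta=\theta T^{\delta/50},\qquad W=T^{\delta/8},\qquad\psi_W=W^{-1}\psi(\cdot/W),\\
t_i^0=\frac{T_i-W}{1+mJ_i},\qquad t_i^1=\frac{T_i}{L^2},\qquad t_*=t_2^1,\qquad t_f=NT .
\end{gather*}
Note that $t_2^0\ge T^{1/6}T_1$. For an integer $k\ge1$ and $\eta>0$ let
\[
\fg_k(\eta)=\frac{am\eta}{(k+m)D_k},\qquad\Pi_k=\prod_{\substack{1\le k'<k\\ k'\equiv k\ (\mathrm{mod}\ m)}}\fg_{k'} .
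\]
These are the gain of one echo and the gain of the chain starting at $k$. Since $aT_i/J_i^3\ge T^{3\delta}$,
\begin{equation}\label{gain}
\Pi_{1+mJ_i}(\eta)\ge T^{2\delta J_i}\qquad\text{for }\eta\ge T_i/2 .
\end{equation}

Our first approximation of the initial profile is $g_0=\mu+\sum_{i=1,2}(g_i^{\rm p}+g_i^{\rm s})+g^{\rm r}$. Let $\fq=\fp/\fp(0)$ and $|b|\le T^{-\delta}$. Up to evenness, the only nonzero modes of the pumps, the seeds and the reservoir are
\begin{align*}
\wh{g_i^{\rm p}}(me_i,\eta)&=-a\,\fp(\eta^{(i)})\prod_{j\ne i}\fq(\eta^{(j)}),\\
\wh{g_i^{\rm s}}(ke_i,\eta)&=\frac{\theta D_k}{T_i}\,\frac{\psi_W(\eta^{(i)}-T_i)}{\Pi_k(\eta^{(i)})}\prod_{j\ne i}\fq(\eta^{(j)}),\qquad k=1+mJ_i,\\
\wh{g^{\rm r}}(e_1\pm e_2,\eta)&=b\,\fp(\eta^{(1)})\fp(\eta^{(2)})\prod_{j>2}\fq(\eta^{(j)}).
\end{align*}
By \eqref{gain} and $\gamma<\frac13-8\delta$, for every $z$ and uniformly in $b$,
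\begin{equation}\label{g0small}
G[g_0-\mu](z)+\sup_{\bt^d\times\br^d}\langle v\rangle^{2d+1}|g_0-\mu|\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}

\subsection{Expansion in histories}

Iterating Duhamel's formula in \eqref{vlasov}, with $g(1)=g_0$, gives
\begin{equation}\label{dyson}
\wh g(t,k,\eta)=\sum_{n\ge0}(-1)^n\sum_{l_1,\dots,l_n}\int_{1<\tau_1<\dots<\tau_n<t}\wh{g_0}(k_0,\eta_0)\prod_{j=1}^n(l_j\cdot\xi_j)\,\wh U_{l_j}(\tau_j)\,d\tau,
\end{equation}
where $k_0=k-\sum l_j$, $\eta_0=\eta-\sum l_j\tau_j$ and
\begin{equation}\label{xi}
\xi_j=\eta_0-k_0\tau_j-\sum_{j'<j}l_{j'}(\tau_j-\tau_{j'})=\eta-k\tau_j-\sum_{j'>j}l_{j'}(\tau_{j'}-\tau_j).
\end{equation}
The formula is valid whenever the series converges absolutely. Indeed, our potentials are analytic in $x$, so the left side is a real analytic function of a parameter multiplying $U$, and \eqref{dyson} is its Taylor series.

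We call a term of \eqref{dyson} a \emph{history}. Each pair $(l_j,\tau_j)$ is a \emph{kick}, which adds $(l_j,l_j\tau_j)$ to the frequency. When $\eta=kt$, the mode $(k,t)$ is the \emph{output}. In Section \ref{sec:back} we also use histories whose times first increase and then decrease, and \eqref{xi} holds for them too. The second expression in \eqref{xi} gives the following rule.
\begin{itemize}
\item[(R)] If the output has $k^{(1)}=0$, and the last kick with $l_j^{(1)}\ne0$ is parallel to $e_1$, then the history contributes zero.
\end{itemize}
A history \emph{starts from} one of the pieces of $g_0$. Except for the seeds, that piece is bounded by $CAe^{-4r_0|\eta_0|}$, where $A=1$ for $\mu$, $A=a$ for a pump and $A=|b|$ for the reservoir.

For a weight $w(t,k)>0$ we set
\[
\|U\|_w=\sum_{k\ne0}\Big(\int w(t,k)|\wh U_k(t)|\,|k|\,dt+\sup_tw(t,k)|\wh U_k(t)|\Big).
\]

\begin{lem}\label{sum}
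Consider a set of histories with $n$ kicks. Suppose the $j$-th kick is taken from a potential $U^j$ with weight $w_j$, where the pairs $(U^j,w_j)$ belong to a list of bounded length. Suppose that on this set the multiplier
\[
\fm=\frac{w(t,k)}{D_k}\,|\wh{g_0}(k_0,\eta_0)|\prod_{j=1}^n\frac{|l_j\cdot\xi_j|}{|l_j|\,w_j(\tau_j,l_j)}
\]
is at most $M\,n!\,e^{-r_0|\eta_0|}$. Then the contribution of the set to $D_k^{-1}\wh g(t,k,kt)$ has $w$-norm at most $C^{n+1}M\prod_j\|U^j\|_{w_j}$.
\end{lem}

\begin{proof}
There are boundedly many values of $k_0$. Once $k_0$ and the kicks are fixed, so is $k$, and $\eta_0$ moves along a line with speed $|k|$ as $t$ varies. Hence the integral of $e^{-r_0|\eta_0|}$ against $|k|\,dt$ and its supremum are bounded. We then integrate over the kicks. Those which come from the same pair $(U^j,w_j)$ and lie in the same monotone part of the history are ordered in time. This yields a factor $\prod_c1/n_c!\le C^n/n!$, where $n_c$ are the sizes of these groups.
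\end{proof}

Each weight below has a distinguished exponential factor $e^{\phi(t,k)}$. The \emph{slack} of a history is
\[
\Sigma=2r_0|\eta_0|+\sum_j\phi_j(\tau_j,l_j)-\phi(t,k).
\]
Thus $\fm$ contains the factor $Ae^{-\Sigma}e^{-2r_0|\eta_0|}$. We omit $e^{-r_0|\eta_0|}$ when we write bounds on $\fm$.

In each application we check that $\Sigma\ge r_0|\eta_0|$, and that $|l_j\cdot\xi_j|/|l_j|$ is at most $C(1+\Sigma)$ times a factor which the $j$-th kick can absorb. Since $(1+\Sigma)^ne^{-\Sigma/2}\lesssim2^nn!$, Lemma \ref{sum} then applies with $e^{-\Sigma/2}$ to spare. The sum over $n$ converges because the potentials are small. By multilinearity, the same bounds give Lipschitz estimates.

A history is \emph{long} if $\Sigma\ge L^{3/2}$, and \emph{short} otherwise. A contribution is \emph{negligible} if both it and its Lipschitz constant are $O(T^{-\infty})$. The remaining factors in $\fm$ will be bounded by a fixed power of $T$, so long histories are negligible. For short histories we use $1+\Sigma\le L^2$ and keep all of $e^{-\Sigma}$.

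A history starting from the seed $g_i^{\rm s}$ is treated as if it began with an additional kick $(\pm(1+mJ_i)e_i,t_i^0)$, applied to a frequency $(0,\eta_0)$ with $|\eta_0|\le3W$. In this case we drop $\eta_0$ from the slack. A shift of this size changes our weights by bounded factors, and it costs a factor $CW$ in Lemma \ref{sum}.

\subsection{BGK waves and continuous dependence}

The one-dimensional marginals of $\omega$ are all equal to $\omega_1(u)=c(1+u^2)^{-(d+2)/2}$.

\begin{lem}\label{bgk}
Let $F$ be real and even on $\br$, and holomorphic with $|F(u)|\le C\langle\Re u\rangle^{-d-2}$ in a strip. Assume that $\int F=1$ and $\int F'(u)u^{-1}du=\Lambda+\beta$ with $\Lambda>0$. Then for small $\sigma\neq 0$ there are an analytic function $Y_\sigma(y)=\sigma\cos y+o(\sigma)$ on $\bt$ of mean zero, and a function $B_\sigma(y,u)$ of $u^2/2+Y_\sigma(y)$, such that
\[
-\Lambda Y_\sigma''+\beta Y_\sigma+h_*(Y_\sigma)=\int B_\sigma\,du-1 .
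\]
Moreover, $\langle\Re u\rangle^{d+2}|B_\sigma-F|\to0$ uniformly on a fixed complex strip as $\sigma\to0$.
\end{lem}

\begin{proof}
Let $F_s=(1-s)F+s\omega_1$. This function is even, and one square root of $u^2+2z$ lies within $|2z|^{1/2}$ of $u$. Hence $F_s(\sqrt{u^2+2z})$ is holomorphic for $u$ in a strip and $z$ small. Let $\mathcal P_s(z)$ be its integral over $u\in\br$. Then $\mathcal P_s(0)=1$, and $\mathcal P_s'(0)=\int F_s'(u)u^{-1}du$. The latter is affine in $s$, equal to $\Lambda+\beta$ at $s=0$, and negative at $s=1$. Consider
\[
\mathcal F(s,Y)=-\Lambda Y''+\beta Y+h_*(Y)+1-\mathcal P_s(Y)\Big/\int_\bt\mathcal P_s(Y)\,dy .
\]
This is an analytic map between the spaces of real even functions of mean zero with norms $\sum j^2e^{|j|}|\wh Y_j|$ and $\sum e^{|j|}|\wh Y_j|$. We have $\mathcal F(s,0)=0$. The operator $\partial_Y\mathcal F(0,0)$ has symbol $\Lambda(j^2-1)$, so its kernel is spanned by $\cos y$ and its range has codimension one. Finally, $\partial_s\partial_Y\mathcal F(0,0)\cos y$ is a nonzero multiple of $\cos y$, which is not in that range.

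Under these hypotheses the Crandall--Rabinowitz theorem \cite{CR} provides zeros $(s(\sigma),Y_\sigma)$ with $s(\sigma)\to0$ and $Y_\sigma=\sigma\cos y+o(\sigma)$. We take $B_\sigma=F_{s(\sigma)}(\sqrt{u^2+2Y_\sigma})/\int\mathcal P_{s(\sigma)}(Y_\sigma)\,dy$. The convergence follows from Cauchy's estimates.
\end{proof}

\begin{lem}\label{cont}
Let $f$ be a solution on $[t_1,t_2]$ with $f(t_2)\in\cA_r$. Assume that $\rho$ is holomorphic and bounded in a fixed strip, and that $\rho-1$ is small. Let $f^j\to f(t_2)$ in $\cA_r$, with $f^j$ real and of mass one. Then for large $j$ there is a solution $f_j$ on $[t_1,t_2]$ with $f_j(t_2)=f^j$, and $f_j(t_1)\to f(t_1)$ in $\cA_{r'}$ for some $r'>0$.
\end{lem}

\begin{proof}
In this proof the constants may depend on $f$, $K$ and $t_2-t_1$. Let $r(t)=2r'e^{\Lambda(t-t_1)}$ and $S_t=\{|\Im x|<r(t)\}$. Consider the densities $\tilde\rho$ that are continuous in $t$, holomorphic in $S_t$, real with mean one on $\bt^d$, and satisfy
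\[
\|(\tilde\rho-\rho)(t)\|_{C^{1/2}(S_t)}\le1,\qquad\|(\tilde\rho-\rho)(t)\|_{L^\infty(S_t)}\le\varepsilon'e^{\Lambda'(t_2-t)} .
\]
The Green function and its gradient are integrable. So the elliptic equation is solved by contraction on each slice $\Im x=\text{const}$, and $\tilde\rho\mapsto\tilde E$ is Lipschitz in the supremum norm. Schauder's estimate gives $|\nabla\tilde E|\le\Lambda-1$ for some $\Lambda$ independent of $r'$, $\varepsilon'$ and $\Lambda'$.

Since $\tilde E$ is real on $\bt^d$, the quantity $|\Im x|+|\Im v|$ grows at most at the rate $\Lambda$ along characteristics. Those issued at time $t$ from $|\Im x|+|\Im v|<r(t)$ therefore exist up to $t_2$. If $r'$ is small, they end in the strip of width $r/2$. Transporting $f^j$ along them and integrating in $v$ defines a new density. It is bounded in $C^1(S_t)$, and it differs from $\rho(t)$ by at most
\[
C\|f^j-f(t_2)\|_{\cA_r}+C\int_t^{t_2}\|(\tilde\rho-\rho)(\tau)\|_{L^\infty(S_\tau)}d\tau .
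\]
The same integral bound holds for differences. Take $\Lambda'$ large and $\varepsilon'=2C\|f^j-f(t_2)\|_{\cA_r}$. For large $j$, interpolation shows that the map preserves our set, and it is a contraction in the weighted supremum norm. Its fixed point gives $f_j$. The characteristics converge uniformly as $j\to\infty$, which gives the last claim.
\end{proof}

\section{Linear echo cascade}\label{sec3}

In this section and in Section \ref{sec:one} we fix $i\in\{1,2\}$. We drop the index $i$ from $J$, $t^0$, $t^1$ and the weights. Potentials depend on $x_i$ only and vanish for $t<t^0$, and frequencies are scalars.

\subsection{Equation for the potential}

For $k\ge1$ and $\eta\ge kt^0$ put $u_k(\eta)=\wh U_k(\eta/k)$. We identify $U$ with $u=(u_k)$. Only $\mu$, $g_i^{\rm p}$ and $g_i^{\rm s}$ contribute to the output $(ke_i,t)$. By \eqref{dyson}, equation \eqref{poisson} for these outputs reads
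\begin{equation}\label{oneD}
u=Su+Qu+u^{\rm s}+\cN(U).
\end{equation}
Here $u^{\rm s}_k(\eta)=D_k^{-1}\wh{g_i^{\rm s}}(ke_i,\eta e_i)$, and
\begin{align*}
(Su)_k(\eta)&=\frac a{D_k}\int\Big(\eta-\eta'+\frac{m\eta'}{k+m}\Big)\fp(\eta-\eta')\,u_{k+m}(\eta')\,d\eta',\\
(Qu)_k(\eta)&=-\frac1{D_k}\int_0^\infty\xi\,\wh\mu(\xi e_i)\,u_k(\eta-\xi)\,d\xi .
\end{align*}
The term $\cN$ collects $h_*$ and all histories with at least two kicks, the seed being counted as a kick. The pump alone has no density for $t\ge1$. It couples $k$ only to $k+m$, because $\xi_1=\eta_0-k_0\tau_1=k(t-\tau_1)$ must be positive.

Let $\tilde S$ and $\tilde Q$ be the same operators in the variables $y_k=\Pi_ku_k$. Since $\Pi_k$ is a monomial of some degree $j\le k/m$,
\begin{equation}\label{Stilde}
(\tilde Sy)_k(\eta)=\int\fp(\eta_0)\Big(1+\frac{\eta_0}{\eta'}\Big)^j\Big(1+\frac{(k+m)\eta_0}{m\eta'}\Big)y_{k+m}(\eta')\,d\eta_0,\qquad\eta'=\eta-\eta_0 .
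\end{equation}
The kernel of $\tilde Q$ is that of $Q$ multiplied by $(\eta/(\eta-\xi))^j\le e^{\xi/t^0}$.

\begin{lem}\label{runs}
For $1\le r\lesssim J$, the operator $\tilde S^r$ from wave number $k+rm$ to wave number $k$ has norm $O(\sqrt r)$ on $L^1$ and on $L^\infty$. The same holds with the weight $e^{|\eta-T_i|/J}$.
\end{lem}

\begin{proof}
In \eqref{Stilde} we have $\eta'\ge(k+m)t^0$. So each step is the convolution with $\fp$ plus an operator of norm $O(1/t^0)$. Expanding the product and using \eqref{powers}, the norm is at most $C\sqrt r\,(1+C\sqrt r/t^0)^r$. This is $O(\sqrt r)$ because $J^2/t^0\lesssim J^3/T_i\to0$. The kernel is supported in $|\eta-\eta'|\le r$, so the weight is harmless.
\end{proof}

\subsection{Resolvent estimates}

For $t\ge t^0$ define
\begin{gather*}
c(t)=\frac1m\log\frac{amt^3}{2K^2T_i^2}+\frac{6m\,t/T_i}{\sqrt{1+t/T_i}},\qquad\lambda(t)=\frac{4\alpha}{T_i}+\int_t^\infty\frac{c(\tau)}{\tau^2}d\tau,\qquad\phi(t,k)=\lambda(t)\max(|k|t,T_i),\\
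\fa(t)=2^{T_i/(mt)},\qquad\fb(t,k)=\begin{cases}T^{10},&t\le t^1,\\ \min\big(T^{10},e^{\dist(kt,T_i\bz)/W}\big),&t>t^1.\end{cases}
\end{gather*}
We write $\|\cdot\|_{[r]}$ for the norm with weight $t\,\fa^r\fb\,e^{\phi}$. The function $c$ is increasing, and
\begin{equation}\label{cfacts}
c(t^0)\ge\frac{2\delta L}m,\qquad c(t^1)\le\frac Lm,\qquad aT_ie^{-mc(t^1)}\le L^7,\qquad(\lambda(\tau)-\lambda(t))\tau\ge c(\tau)\Big(1-\frac\tau t\Big)
\end{equation}
for $\tau\le t\le\infty$. A kick is \emph{early} if $\tau\le t^1$, and \emph{late} otherwise. At an early time, any negative power of $\fa$ is $O(T^{-\infty})$.

Let $w_k(\eta)$ be the value of $t\,\fa\,e^\phi$ at $t=\eta/k$. Since $\lambda(t)+c(t)/t\lesssim L/t^0$, differentiation gives
\begin{equation}\label{slow}
|\partial_\eta\log w_k|+|\partial_\eta\log\Pi_k|\lesssim LT_i/(t^0)^2=o(1/J).
\end{equation}
The next lemma says that the weight pays for every echo, and that it is almost exact at frequency $T_i$.

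\begin{lem}\label{step}
Let $k\ge1$, $l=k+m$ and $\eta\ge lt^0$. Then
\begin{equation}\label{step1}
\fg_k(\eta)\,w_k(\eta)\le\min\big(1,2T_i^2/\eta^2\big)\,w_l(\eta).
\end{equation}
Moreover, for $k=1+mj$ with $0\le j\le J$,
\begin{equation}\label{step2}
w_k(T_i)/\Pi_k(T_i)\lesssim(1+j)^C\,T_i\,T^{\delta/100}.
\end{equation}
\end{lem}

\begin{proof}
Put $s=\eta/l$, $t=\eta/k$, $z=T_i/\eta$ and $\bar z=\max(1,z)$. Since $1/s-1/t=m/\eta$,
\[
\frac{w_k}{w_l}\le\frac lk\,2^{-z}e^{-mc(s)\bar z},\qquad\fg_k\le\Big(\frac lk\Big)^2\frac{ams^3}{K^2T_i^2}\,z^2 .
\]
We have $l/k\le1+2m^2/l\le\bar z\,(1+2m^2s/T_i)$. The inequality $\log(1+x)\le x/\sqrt{1+x}$ gives
\[
(1+2m^2s/T_i)^3\,\frac{ams^3}{K^2T_i^2}\le2e^{mc(s)} .
\]
So $\fg_kw_k/w_l$ is at most $2^{1-z}z^2\le\min(1,2z^2)$ if $z\le1$, and at most $z^5(2e^{mc(s)})^{1-z}\le1$ if $z\ge1$. This proves \eqref{step1}.

At $\eta=T_i$ we have, in the other direction, $w_l/w_k\le2(k/l)e^{mc(T_i/k)}\le e^{C/k}\fg_k$. We multiply these inequalities along the chain. Then \eqref{step2} follows from $\lambda(T_i)T_i\le4\alpha+L/m+C$ and $801/m\le\delta/100$.
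\end{proof}

By \eqref{slow} and \eqref{step2}, the seed, viewed as a kick, has size at most $T^C$ for the weight of $\|\cdot\|_{[1]}$.

\begin{prop}\label{resolvent}
Let $\ell(t,k)=\min(|k|,1+T_i/t)^2$. Then
\[
\|(I-S-Q)^{-1}u\|_{[1]}\lesssim\|\ell u\|_{[1]}\lesssim\min\big(\|u\|_{[5/4]},\,T^2\|u\|_{[1]}\big).
\]
\end{prop}

\begin{proof}
The second inequality is clear. We first show that $\|(I-S)^{-1}u\|_{[1]}\lesssim\|\ell u\|_{[1]}$. We may assume that $u$ has a single wave number $l$, so that $S^ru=0$ for $r\ge l/m$. Choose $C_0$ with $C_0^2\ge32\|\fp\|_{L^1}$.

Suppose that $u$ is supported in $\eta'\ge C_0T_i$. Then all its iterates are supported in $\eta\ge C_0T_i/2$. By \eqref{step1} and \eqref{slow}, each step has norm at most $1/2$.

Suppose now that $u$ is supported in $\eta'=ls\le C_0T_i$. Then $l\lesssim J$ and $l^2\lesssim\ell(s,l)$. In the weighted variables, the kernel of $S^r$ is that of $\tilde S^r$ multiplied by the ratio of $\fb w/\Pi$ at the output and at the input. The ratio of $w/\Pi$ is bounded, by \eqref{step1} and \eqref{slow}. So is the ratio of $\fb$: either $s\le t^1$ and $\fb$ is maximal at the input, or $l\lesssim L^2$ and $|\eta-\eta'|\le W$. Operator norms on $L^1$ and $L^\infty$ depend only on the modulus of the kernel. Lemma \ref{runs} therefore bounds the sum over $r$ by $Cl^{3/2}\lesssim\ell$, as claimed.

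Next, the weight at $\eta$ is at most $e^{\xi/J+\xi/W}$ times the weight at $\eta-\xi$. Since $\ell/D_k\le K^{-2}$, we get $\|\ell Qu\|_{[1]}\lesssim K^{-2}\|u\|_{[1]}$. For $K$ large, a Neumann series in $Q(I-S)^{-1}$ concludes the proof.
\end{proof}

\subsection{Estimate on the linear solution}

\begin{prop}\label{linear}
The potential $U^\lin=(I-S-Q)^{-1}u^{\rm s}$ satisfies $\|U^\lin\|_{[1]}\le T^C$ and $\|U^\lin\|_{[3/4]}\le\vartheta/2$. Its last echo is
\begin{equation}\label{pulse}
u_1^\lin(\eta)=\frac\theta{T_i}\big(\psi_W(\eta-T_i)+\varrho(\eta)\big),\qquad\|e^{|\eta-T_i|/J}\varrho\|_{L^1}+W\|e^{|\eta-T_i|/J}\varrho\|_{L^\infty}\lesssim K^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Only the wave numbers $k=1+mj$, $0\le j\le J$, are present. The functions $y_k=T_i\theta^{-1}\Pi_ku_k^\lin$ solve $y=\tilde Sy+\tilde Qy$ with the source $\psi_W(\cdot-T_i)$ at $j=J$. Let $y^{\rm a}$ solve the same system with $(\tilde Sy)_k$ replaced by $y_{k+m}$. On functions supported in $\eta\ge T_i-W$, consider the norm
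\[
\|y\|_\sharp=\sum_{r\le p+1}W^r\|e^{2|\eta-T_i|/W}\partial^ry\|_{L^1}.
\]
At wave number $k$, the operator $\tilde Q$ preserves this support and has $\sharp$-norm $O(1/D_k)$. Since $\sum1/D_k\lesssim K^{-2}$,
\[
\|y_k^{\rm a}-\psi_W(\cdot-T_i)\|_\sharp\lesssim K^{-2}\qquad\text{for all }k.
\]

Let $|\cdot|$ be the norm of $L^1\cap L^\infty$ with weight $e^{|\eta-T_i|/J}$. Expand the factor multiplying $\fp(\eta_0)$ in \eqref{Stilde} to order $p$ in $\eta_0$. The moment conditions on $\fp$ give $|(\tilde Sy^{\rm a})_k-y^{\rm a}_{k+m}|\lesssim W^{-p}$. Iterating the equation for $y-y^{\rm a}$ along the chain and using Lemma \ref{runs}, we find
\[
\max_k|y_k-y_k^{\rm a}|\lesssim\sum_{k'}\sqrt{k'}\Big(\frac{\max_k|y_k-y_k^{\rm a}|}{D_{k'}}+W^{-p}\Big).
\]
For $K$ large this gives $|y_k-y_k^{\rm a}|\lesssim J^{3/2}W^{-p}\le T^{-24}$. Since $\Pi_1=1$, we obtain \eqref{pulse}.

By \eqref{slow} and \eqref{step2}, $w_k/\Pi_k\lesssim(1+j)^CT_iT^{\delta/100}e^{|\eta-T_i|/2J}$. This gives the bound in $\|\cdot\|_{[1]}$, and shows that the region $\eta\ge2T_i$ contributes $O(T^{-\infty})$. For $\eta\le2T_i$ we have $\fa^{-1/8}\le2^{-j/16}$. We use $\fb\,\fa^{-1/8}\le e^{|\eta-T_i|/W}$ for $y^{\rm a}$, and $\fb\le T^{10}$ for $y-y^{\rm a}$. Summing over $j$ gives $\|U^\lin\|_{[3/4]}\lesssim\theta T^{\delta/100}$.
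\end{proof}

\section{Nonlinear echo cascades}\label{sec4}

In all the norms of this section, times are restricted to $t\le t_f\le T^2$.

\subsection{Bound on one cascade}\label{sec:one}

\begin{lem}\label{nonlinear}
If $\|U\|_{[3/4]},\|U'\|_{[3/4]}\le2\vartheta$, then $\|\cN(U)-\cN(U')\|_{[5/4]}\le L^C\vartheta\|U-U'\|_{[3/4]}$.
\end{lem}

\begin{proof}
At a fixed time, the weight of $\|\cdot\|_{[5/4]}$ at a sum of two or more wave numbers is at most the product of their weights in $\|\cdot\|_{[3/4]}$. Since $|k|\le D_k$, this takes care of $h_*$.

For a history we have $|k|t\le|\eta_0|+\sum|l_j|\tau_j$. Hence \eqref{cfacts} and \eqref{xi} give
\begin{equation}\label{slack1}
\Sigma\ge r_0|\eta_0|+\sum_jc(\tau_j)|l_j|\Big(1-\frac{\tau_j}t\Big),\qquad|\xi_j|\lesssim\tau_j(1+\Sigma).
\end{equation}
Also $\fb(t,k)\le e^{|\eta_0|/W}\prod\fb(\tau_j,l_j)$ and $\fa(t)^{5/4}\le\fa(\tau_1)^{1/2}\fa(\tau_2)^{3/4}$. Therefore
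\[
\fm\lesssim A\,\fa(\tau_1)^{-1/4}e^{-\Sigma}\,\Xi,\qquad\Xi=t\prod_j\frac{|\xi_j|}{\tau_j}.
\]
Histories which are long or contain an early kick (in particular the seed) are negligible. For the others it suffices to prove $\fm\le L^{Cn}$.

We claim that $\Xi\le L^{Cn}T_i$, and that $\Xi\le L^{Cn}$ if the history starts from $\mu$. In the latter case $|\xi_1|=|\eta_0|\le L^2$ and $\tau_1\ge T_i/L^2$. So the claim is clear if $t\le T_iL^7$.

Let $t>T_iL^7$. By \eqref{slack1}, the kicks before time $T_iL^4$ have $\sum|l_j|\lesssim L^{1/2}$. They lead to a frequency $(k',\eta')$ with $|\eta'|\le T_iL^5$. Since $|k|t>T_iL^7$, there are further kicks. For these $c(\tau_j)\ge L^2$, so
\[
|\eta'-k't|\le\sum_{\tau_j>T_iL^4}|l_j|(t-\tau_j)\le tL^{-1/2}.
\]
Hence $k'=0$. The first of these further kicks then has $\xi_j=\eta'$ and $\tau_j\ge t/2$. This proves the claim, including the case $j=1$, where $\eta'=\eta_0$.

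The claim settles the histories starting from $\mu$. For those starting from the pump, the identity $\sum l_j(t-\tau_j)=\eta_0-k_0t$ and \eqref{slack1} give $\Sigma\ge(m-1/t)c(t^1)$. By \eqref{cfacts}, $aT_ie^{-\Sigma}\le L^C$.
\end{proof}

Since $\cN(0)=0$, Propositions \ref{resolvent} and \ref{linear} and Lemma \ref{nonlinear} show that $R\mapsto(I-S-Q)^{-1}\cN(U^\lin+R)$ is a contraction of the ball $\|R\|_{[1]}\le\vartheta/2$. Restoring the index $i$, we have proved the following.

\begin{prop}\label{one}
For $i=1,2$, equation \eqref{oneD} has a solution $U_i(t,x_i)$ on $[1,t_f]$ with
\[
\|U_i\|_{[3/4]}\le\vartheta,\qquad\|U_i\|_{[1]}\le T^C,\qquad\|U_i-U_i^\lin\|_{[1]}\le L^C\vartheta^2 .
\]
\end{prop}

\subsection{Bound on the interaction of the two cascades}

A mode $(k,t)$ is \emph{axial} if $k^{(1)}=0$, and \emph{oblique} otherwise. It is \emph{admissible} if it is axial or if $t\le t_*$. We look for a potential
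\begin{equation}\label{ansatz}
U=\mathbf 1_{t\le t_*}U_1(t,x_1)+U_2(t,x_2)+Z(t,x_1,x_2),
\end{equation}
where $Z$ is supported on admissible modes with $t\ge t_2^0$. For $Z$, the norm $\|\cdot\|_{[r]}$ is defined by the weight
\[
t\,\fa_2(t)^r\,\fb_2(t,k^{(2)})\,T^{5\nu(t,k)}\,e^{\phi_Z(t,k)},\qquad\phi_Z(t,k)=\phi_2(t,k^{(2)})+\Big(\frac{2\alpha}{T_1}+\frac{L^2}t\Big)|k^{(1)}|t .
\]
Here $\nu=0$ on axial modes, where we recover the norms of Section \ref{sec3}. On oblique modes we have $\fb_2=T^{10}$, and we set
\[
\nu(t,k)=\#\big\{(\iota,q)\in\{1,m\}\times\{1,\dots,m\}:\ qT_1|k^{(2)}|>\iota|k^{(1)}|t\big\}.
\]
The next lemma shows that every strong oblique echo lowers $\nu$. We will use it in both directions of time.

\begin{lem}\label{oblique}
Consider a short history, not starting from a seed, made of $n\ge0$ late kicks of $U_1$ and one last kick $(l,s)$. Let $(k',\eta')$ be the frequency before the last kick, and $\xi=\eta'-k's$. Assume that $k'^{(1)}=0$, that the output $(k,t)$ is oblique, that $s\ne t$ lie in $[t_2^0,t_*]$, and that
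\[
\Sigma\ge r_0|\eta_0|+\sum_{j\le n}\big(c_1(\tau_j)+\alpha\tau_j/T_1\big)|l_j| .
\]
Let $(k_-,t_-)$ be the earlier and $(k_+,t_+)$ the later of the modes $(l,s)$ and $(k,t)$. Then $t_+-t_-\le T_1L$ and $\Delta\nu:=\nu(t_-,k_-)-\nu(t_+,k_+)\ge0$. Moreover, the quantity
\[
Ae^{-\Sigma}\,T^{-5\Delta\nu}\,\frac{|\xi|}{D_k}\prod_{j\le n}\frac{|\xi_j^{(1)}|}{\tau_j\,\fb_1(\tau_j,l_j)}
\]
is $O(K^{-2})$ if $n=0$, and at most $L^{Cn}$ if $n\ge1$.
\end{lem}

\begin{proof}
Since the history is short, $|\eta'|\le T_1L$ and $|\xi_j^{(1)}|\le L^2\tau_j$. We have
\begin{equation}\label{reson}
k(t-s)=\eta'-k's,\qquad l(t-s)=\eta'-k't .
\end{equation}
In particular $k^{(1)}=l^{(1)}$ and $|k^{(1)}|(t_+-t_-)=|\eta'^{(1)}|\le T_1L$.

Suppose first that $k'^{(2)}=0$. Then $k=l$, so $\Delta\nu\ge0$, and $\xi=\eta'$. If the history starts from $\mu$ and $n=0$, we use $|\eta_0|e^{-\Sigma}\lesssim1$. If it starts from $\mu$ and $n\ge1$, we use $|\xi_1|/\tau_1\le L^4/T_1$. Otherwise it starts from $g_1^{\rm p}$. Then $\sum|l_j|\ge m$, so $aT_1e^{-\Sigma}\le L^7$ by \eqref{cfacts}.

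Suppose now that $|k'^{(2)}|=\iota\in\{1,m\}$. The history starts from $g^{\rm r}$ or $g_2^{\rm p}$, so $A\le T^{-\delta}$, $|\eta'^{(2)}|\le\frac12$ and $|\xi|\lesssim T$. By \eqref{reson}, $k_+^{(2)}$ and $k_-^{(2)}$ have the same sign, and
\[
|k_\pm^{(2)}|(t_+-t_-)=\iota t_\mp+O(1),\qquad|k_-^{(2)}|=|k_+^{(2)}|+\iota .
\]
Thus $\Delta\nu\ge0$. The bound is immediate in three cases:
\begin{itemize}
\item if $|k_+^{(2)}|\ge T^{1/2}$, because then $D_k\ge T$;
\item if $|\eta'^{(1)}|>(m+\frac12)T_1$, because then $\Sigma\ge\alpha m=200L$;
\item if $\dist(\eta'^{(1)},T_1\bz)>11WL$, because then $\prod\fb_1(\tau_j,l_j)\ge T^{10}$.
\end{itemize}
In the remaining case, $|k_+^{(2)}|<T^{1/2}$ and $|\eta'^{(1)}|=qT_1+O(WL)$ with $0\le q\le m$. The value $q=0$ would give $|k_+^{(2)}|\gtrsim t_2^0/(WL)$, which is too large. Hence $q\ge1$, and
\[
\frac{qT_1|k_+^{(2)}|}{\iota|k^{(1)}|t_-}=1+O\Big(\frac{WL}{T_1}\Big)=1+o(T^{-1/2}).
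\]
On the other hand, $|k_-^{(2)}|/|k_+^{(2)}|$ and $t_+/t_-$ both exceed $1+\frac12T^{-1/2}$. So the pair $(\iota,q)$ is counted in $\nu(t_-,k_-)$ and not in $\nu(t_+,k_+)$. Therefore $\Delta\nu\ge1$, which gives the bound.
\end{proof}

\begin{prop}\label{two}
For $|b|\le T^{-\delta}$ there is $Z$, continuous in $b$, with $\|Z\|_{[1]}=O(T^{-\infty})$ and the following property. The potential \eqref{ansatz} and the solution $g$ of \eqref{vlasov} with $g(1)=g_0$ satisfy \eqref{poisson} for all admissible modes with $t\le t_f$.
\end{prop}

\begin{proof}
We say that the kicks of $U_2$ and $Z$, and the seed $g_2^{\rm s}$, are \emph{of the second kind}. A history with no such kick has $k^{(2)}t=\eta_0^{(2)}$ and $k^{(2)}=k_0^{(2)}$, which forces $k^{(2)}=0$. These histories make up equation \eqref{oneD} for $i=1$, which $U_1$ solves.

Write $Z=Z^\ax+Z^\ob$ for the axial and oblique parts. Consider the histories whose output and kicks of the second kind are all axial. By (R), they contribute zero if they contain a kick of $U_1$. The others make up equation \eqref{oneD} for $i=2$, with the potential $U_2+Z^\ax$.

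Let $\mathcal M(Z)$ be the contribution of all remaining histories and of all remaining monomials of $h_*$. We must solve
\begin{equation}\label{Zeq}
Z^\ax=(I-S-Q)^{-1}\big[\cN(U_2+Z^\ax)-\cN(U_2)+\mathcal M^\ax(Z)\big],\qquad Z^\ob=\mathcal M^\ob(Z).
\end{equation}
We work in the ball $\|Z\|_{[1]}\le\vartheta$ and measure $\mathcal M$ in $\|\cdot\|_{[1]}$. If a history has exactly one kick of the second kind, we measure that kick in $\|\cdot\|_{[1]}$. All other kicks are measured in $\|\cdot\|_{[3/4]}$. In either case the factor $\fa_2(t)$ of the output is compensated, and $t\,\fb_2T^{5\nu}$ is at most a fixed power of $T$.

For $t\ge t_2^0$ we have $2\alpha/T_1+L^2/t\le3\alpha/T_1$. As in \eqref{slack1},
\[
\Sigma\ge r_0|\eta_0|+\sum_{\text{kicks of }U_1}\Big(c_1(\tau_j)+\frac{\alpha\tau_j}{T_1}\Big)|l_j|+\sum_{\text{second kind}}\big(c_2(\tau_j)|l_j^{(2)}|+L^2|l_j^{(1)}|\big)\Big(1-\frac{\tau_j}t\Big),
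\]
and $|l_j\cdot\xi_j|\lesssim|l_j|\tau_j(1+\Sigma)$. The following contributions to $\mathcal M$ are negligible.
\begin{itemize}
\item Histories with axial output. They contain an oblique kick of $Z$, whose exponent in the first direction is not used by the output. So $\Sigma\ge t_2^0/T_1$.
\item Histories with oblique output and no oblique kick of $Z$. Here $t\le|\eta_0|+\sum_{U_1}|l_j|\tau_j$, so again $\Sigma\ge t_2^0/T_1$.
\item Histories with oblique output and at least two kicks of the second kind. They gain $\fa_2(t)^{-1/2}$, and $t\le t_*$.
\item Histories with an early kick of $U_1$ or the seed $g_1^{\rm s}$, and all long histories.
\item The monomials of $h_*$. They live on $[t_2^0,t_*]$. Each has two factors of the second kind, and gains $\fa_2(t)^{-1/2}$, or has a factor $U_1$, and gains $e^{-\alpha t/T_1}$.
\end{itemize}

What is left are short histories with oblique output, made of late kicks of $U_1$ and one oblique kick $(l,s)$ of $Z$. The kicks of $U_1$ occur before time $T_1L$, so $(l,s)$ comes last. If $k'^{(1)}\ne0$, then \eqref{reson} gives $|l^{(1)}|(t-s)\ge t/2$, so $\Sigma\ge L^2/2$ and the history is long. Hence Lemma \ref{oblique} applies. Since $t/s\le2$, it shows that these histories define a linear operator of norm $O(K^{-2})+L^C\vartheta$.

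By Proposition \ref{resolvent} and Lemma \ref{nonlinear}, the right side of \eqref{Zeq} is therefore a contraction, uniformly in $b$. It is affine in $b$, and it is $O(T^{-\infty})$ at $Z=0$.
\end{proof}

\subsection{Truncation of the final state}\label{sec:back}

Let $U$ and $g$ be given by Proposition \ref{two}. Let $\chi_0\in C_c^\infty(-1,1)$ be even and equal to $1$ on $[-\frac12,\frac12]$. We denote by $P$ the Fourier multiplier with symbol
\[
\chi_0(\eta^{(1)}/t_*)\,\chi_0(k^{(2)}/N)\,\chi_0(\eta^{(2)}/t_f).
\]
We now construct an exact solution $g'$ with $g'(t_f)=Pg(t_f)$. Its potential will be $U+V$, with $V$ supported on admissible modes with $1\le t\le t_f$. The norm $\|V\|$ is defined by the weight $T^{5\nu'}e^{\phi_V}$, where
\[
\phi_V(t,k)=\Psi(t)+\sum_{i=1,2}\kappa_i(t)|k^{(i)}|t,\qquad\kappa_i(t)=\frac\alpha{T_i}\Big(1-\frac1{2\sqrt{1+t/T_i}}\Big).
\]
We set $\nu'=2m-\nu$ on oblique modes with $t\ge T^{0.9}$, and $\nu'=0$ elsewhere. The function $\Psi$ is given by $\Psi(1)=0$ and
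\[
\Psi'(t)=T^\delta t^{-1/2}\ \text{ on }[1,2T^{0.9}],\qquad\Psi'(t)=T^\delta(a/t)^{1/2}\ \text{ on }(2T^{0.9},2T],\qquad\Psi'(t)=0\ \text{ afterwards}.
\]
Note that $0\le\Psi\le T^{1/2-3\delta}=NT^{-2\delta}$.

\begin{prop}\label{back}
There is $V$ with $\|V\|\le e^{-N/L^3}$ and the following property. Let $g'$ solve \eqref{vlasov} with $g'(t_f)=Pg(t_f)$ and with the potential $U+V$, extended by zero for $t>t_f$. Then \eqref{poisson} holds for all $k\neq 0$ and all $t\ge1$.
\end{prop}

\begin{proof}
\emph{Step 1: the equation for $V$.} For $t>t_f$ both sides of \eqref{poisson} vanish, by the support of $P$. For $t>t_*$ the potential depends only on $x_2$, so $\wh{g'}(t)$ is supported in $|\eta^{(1)}|<t_*$. Both sides therefore vanish on the modes which are not admissible. On admissible modes we need
\begin{equation}\label{Veq}
D_k\wh V_k+\wh{\big(h_*(U+V)-h_*(U)\big)}_k=\wh{(g'-g)}(t,k,kt).
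\end{equation}
Let $\mathcal U(t,s)$ be the propagator of \eqref{vlasov} for $U+V$, and $\mathcal L_V$ the right side of \eqref{vlasov} for $V$. Then
\[
(g'-g)(t)=\mathcal U(t,t_f)(P-1)g(t_f)-\int_t^{t_f}\mathcal U(t,s)\,\mathcal L_V(s)g(s)\,ds .
\]
We expand $g$ and $\mathcal U$ in histories. In the integral, a history consists of \emph{forward} kicks of $U$ before time $s$, one kick $(l,s)$ of $V$, and \emph{backward} kicks of $U$ or $V$ at times decreasing from $s$ to $t$. In the first term, the kick $(l,s)$ is replaced by the multiplier $P-1$ at time $t_f$. We solve \eqref{Veq} by contraction in the ball $\|V\|\le e^{-N/L^3}$.

The term $h_*$ has Lipschitz constant $O(\vartheta)$. Indeed, $\nu'$ vanishes unless $t\in[T^{0.9},t_*]$. On that interval, $U(t)$ is $O(T^{-\infty})$ in the algebra with weight $\exp(\sum\kappa_i|k^{(i)}|t)$.

\emph{Step 2: the slack.} We measure $U_1$, $U_2$ and $Z$ in $\|\cdot\|_{[3/4]}$. Since $\kappa_i\le\alpha/T_i$, we have $\Sigma\ge r_0|\eta_0|+\Psi(s)-\Psi(t)+\sum_j\Sigma_j$, where
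\begin{equation}\label{slack3}
\Sigma_j=\begin{cases}
\big(c_i(\tau_j)+3\alpha\tau_j/T_i\big)|l_j|&\text{for a kick of }U_i,\\[2pt]
|l_j|+\alpha\sum_i|l_j^{(i)}|\tau_j/T_i&\text{for a kick of }Z,\\[2pt]
\displaystyle\frac\alpha4\sum_i\frac{|l_j^{(i)}|(\tau_j-t)}{(1+T_i/\tau_j)\sqrt{T_i(T_i+t)}}&\text{for a kick of }V.
\end{cases}
\end{equation}
The last line is a lower bound for $\sum_i(\kappa_i(\tau_j)-\kappa_i(t))|l_j^{(i)}|\tau_j$. A kick of $V$ which precedes the $j$-th kick in the history occurs at a time $\tau_{j'}\ge\tau_j\ge t$. So \eqref{xi} gives
\[
|\xi_j^{(i)}|\lesssim\tau_j(1+T_i/\tau_j)^2(1+\Sigma).
\]
A kick of $U_i$ absorbs $\tau_j(1+T_i/\tau_j)^2$ into its weight, with $\fa_i(\tau_j)^{-1/2}$ to spare. For a kick of $Z$ or $V$ this factor is at most $T^4$, and the norms of $Z$ and $V$ are $O(T^{-\infty})$.

For the histories containing $P-1$, we leave $\Psi$ out of the slack and pay a factor $e^{\Psi(t)}$. The support of $P-1$ forces $\Sigma\ge N/L^2$, because $t_*/T_1=N/L^2$ and $t_f/T_2=N$. Their contribution and its Lipschitz constant are thus at most $e^{-N/(4L^2)}$.

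In the integral, we discard as negligible the long histories and those containing a seed, an early kick of $U_1$ or $U_2$, a kick of $Z$, or a second kick of $V$. The remaining histories are linear in $V$. Let $n$ be their number of kicks of $U$. It suffices to show that
\begin{equation}\label{goal}
\fm\lesssim K^{-2}\ \text{ if }n=0,\qquad\fm\le L^{Cn}\ \text{ if }n\ge1 .
\end{equation}
By \eqref{slack3}, the kicks of $U_i$ satisfy $\sum|l_j|\lesssim L^{1/2}$ and $\sum|l_j|\tau_j\lesssim T_iL^{1/2}$. Let $(k',\eta')$ be the frequency just before the kick $(l,s)$, and let $\xi=\eta'-k's$. Then $|\eta'^{(i)}|\le T_iL$.

\emph{Step 3: $t\ge T^{0.9}$, and $k$ or $l$ is oblique.} If only $l$ is oblique, then $\Sigma\ge\kappa_1(s)s$ and the history is long. If only $k$ is oblique, then $t\le|\eta_0|+\sum_{U_1}|l_j|\tau_j\le T_1L$, which is false. So both are oblique, and $s\le t_*$. There is then no late kick of $U_2$, and no backward kick. If $k'^{(1)}\ne0$, then $|l^{(1)}|(s-t)\ge t/2$ by \eqref{reson}, so $\Sigma\ge(t/T_1)^{1/2}$ and the history is long. Hence Lemma \ref{oblique} applies. Since $\nu'(t,k)-\nu'(s,l)=-\Delta\nu$, it gives \eqref{goal}.

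\emph{Step 4: the other cases.} Now $\nu'(t,k)=0$. For $t\le T$, the bound $\Psi(s)-\Psi(t)\le L^{3/2}$ implies $s\le2t$ and
\begin{equation}\label{close}
\frac{(s-t)^2}s\le L^3T^{-2\delta}\ \text{ if }t<T^{0.9},\qquad\frac{a(s-t)^2}s\le L^3T^{-2\delta}\ \text{ if }T^{0.9}\le t\le T.
\end{equation}
All the kicks of $U$ come from a single $U_i$. If $t<T^{0.9}$, then $s<t_*$ and $i=1$. If $t\ge T^{0.9}$, then $k$ and $l$ are axial. By (R) we then have $i=2$, and the history starts from $\mu$ or $g_2^{\rm p}$.

If the history starts from $\mu$ and has no forward kick, then $\xi=\eta_0$ and \eqref{goal} is clear. If it starts from $\mu$ and has a forward kick, then $|\xi_1|/\tau_1\le L^4/T_i$. In all remaining cases, therefore,
\[
\fm\lesssim L^{Cn}A'e^{-\Sigma}|\xi|/D_k,
\]
where $A'=1/T_i$ for $\mu$ and $A'=A$ otherwise. We distinguish three situations.

(a) $t\le T$ and $|\xi|\ge s/2$. By the second expression in \eqref{xi}, $|\xi|\le(|k|+L)(s-t)$. Hence $|\xi|/D_k\lesssim L^2(s-t)^2/s$. We have $A'\le1$, and $A'\le a$ if $t\ge T^{0.9}$. So \eqref{close} gives \eqref{goal}.

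(b) $t\le T$ and $|\xi|<s/2$. The history starts from $\mu$ or $g_i^{\rm p}$, since otherwise $|\xi^{(2)}|\ge s-\frac12$. Either $s\le2T_iL$ or $k'=0$, so $|\xi|\lesssim T_iL$. This settles the case of $\mu$. For the pump, $|\xi|\ge ms-\frac12-s\sum|l_j|$, where the sum is over the forward kicks. Hence $\sum|l_j|\ge m$. Thus $n\ge1$, and $aT_ie^{-\Sigma}\le L^7$ by \eqref{cfacts}.

(c) $t>T$. By \eqref{slack3}, the kick of $V$ and the backward kicks satisfy
\begin{equation}\label{latekick}
|l_j|(\tau_j-t)\le12\,\Sigma_j\sqrt{Tt}/\alpha .
\end{equation}
So $s-t$ and $|\eta'-k't|$ are $O(\sqrt{LTt})$. If $t\ge TL^2$, this forces $k'=0$. In either case $|\xi|\le TL^C$, which settles the case of $\mu$. For the pump, we have $\sum|l_j||1-\tau_j/t|\ge m-1/t$, where the sum is over all kicks. If $n=0$, then \eqref{latekick} gives $\Sigma\ge\alpha(m-1)/12\ge10L$. If $n\ge1$, we note that $c_2(t_*)\le\alpha/12$. By \eqref{slack3} and \eqref{latekick}, every kick then satisfies $\Sigma_j\ge c_2(t_*)|l_j||1-\tau_j/t|$. Hence $aTe^{-\Sigma}\le L^C$ by \eqref{cfacts}.

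This proves \eqref{goal}. The map defined by \eqref{Veq} has Lipschitz constant $O(K^{-2})+o(1)$, and its norm at $V=0$ is at most $e^{-N/(4L^2)}$. So it has a fixed point in the ball.
\end{proof}

The potential $U+V$ is bounded in a fixed complex strip. Hence $g'$ is continuous in time, and by \eqref{poisson} so is the potential. It follows that $g'$ is a smooth solution.

\subsection{Bound on the initial datum}

\begin{prop}\label{datum}
For every $z$, uniformly in $|b|\le T^{-\delta}$,
\[
G[g'(1)-\mu](z)+\sup_{\bt^d\times\br^d}\langle v\rangle^{2d+1}|g'(1)-\mu|\longrightarrow0\qquad\text{as }N\to\infty.
\]
Moreover, $Pg(t_f)\in\cA_{1/T}$.
\end{prop}

\begin{proof}
Put $T_i=T$ for $i\ge3$, and let $\mathcal D_r=\{|\Im x_i|<r,\ |\Im v_i|<r/T_i\text{ for all }i\}$. On these domains we use the supremum norm with weight $\langle\Re v\rangle^{2d+1}$. The characteristics of \eqref{vlasov} are
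\[
\dot x=t\nabla U(t,X),\qquad\dot v=-\nabla U(t,X),\qquad X=x+tv .
\]
By Propositions \ref{one} and \ref{two}, with suprema taken over $|\Im X_i|\le5+8t/T_i$,
\[
\int\Big(\sum_i(T_i+t)\sup|\partial_iU|+t\sup|\nabla^2U|\Big)dt\lesssim\vartheta .
\]
So the flow $\Phi$ of $U$ from time $1$ to time $t_f$, and its inverse, move $x_i$ by $o(1)$ and $v_i$ by $o(1/T_i)$ on $\mathcal D_4$. By \eqref{gain}, $g_0$ is bounded on $\mathcal D_5$. Hence $g(t_f)=g_0\circ\Phi^{-1}$ is bounded on $\mathcal D_4$. Shifting contours in each of the three factors of $P$, we see that $(1-P)g(t_f)$ is at most $T^Ce^{-N/(2L^2)}$ on $\mathcal D_2$. This proves the last claim.

Let $\Phi'$ be the flow of $U+V$ from time $1$ to time $t_f$. On $|\Im X_i|\le8t/T_i$ we have $\int\sup|\nabla V|\,dt\le\|V\|$. Since $\ddot X=-\nabla(U+V)$, a trajectory starting in $\{|\Im x|,|\Im v|<1/T\}$ satisfies $|\Im X_i(t)|\le3t/T_i$ and ends in $\mathcal D_{3/2}$. Gronwall's lemma, applied to the difference of the positions divided by $t$, gives $|\Phi'-\Phi|\le T^C\|V\|$ on this set. Now
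\[
g'(1)-g_0=\big((P-1)g(t_f)\big)\circ\Phi'+g(t_f)\circ\Phi'-g(t_f)\circ\Phi .
\]
By Cauchy's estimates, this has norm at most $e^{-N/L^4}$ in $\cA_{1/T}$. Its Fourier transform and the first $d$ derivatives in $\eta$ are thus $O(e^{-N/L^4}e^{-|(k,\eta)|/2T})$. Since $zr^\gamma\le r/4T+C_zT^{\gamma/(1-\gamma)}$, we obtain
\[
G[g'(1)-g_0](z)^{1/2}\le T^C\exp\big(C_zT^{\gamma/(1-\gamma)}-N/L^4\big).
\]
This tends to zero, because $\gamma/(1-\gamma)<\frac12-12\delta$ and $N=T^{1/2-\delta}$. We conclude with \eqref{g0small}.
\end{proof}

\subsection{Final state and asymptotic behaviour}

Recall that $\bfn=(1,N,0,\dots,0)$, and let $e=\bfn/|\bfn|$. Let $F(u)$ be the marginal in $u=v\cdot e$ of the spatial average of $Pg(t_f)$. It is even and has mass one. By Proposition \ref{datum}, it has the regularity and decay required in Lemma \ref{bgk}.

\begin{prop}\label{critical}
There is $b\in[-T^{-\delta},0]$ such that $\int F'(u)u^{-1}du=K^2|\bfn|^2+\beta$.
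\end{prop}

\begin{proof}
Since $F$ is even,
\[
\int\frac{F'(u)}u\,du=-\int_0^\infty\zeta\wh F(\zeta)\,d\zeta=|\bfn|^2I(b),\qquad I(b)=-\int_0^\infty\zeta\,\wh{Pg}(t_f,0,\zeta\bfn)\,d\zeta .
\]
We insert \eqref{dyson}, and define the slack with no output weight. Then $|l_j\cdot\xi_j|\lesssim|l_j|\tau_j(1+\Sigma)$ and $\zeta\lesssim T_1(1+\Sigma)$. As $\zeta$ varies, $\eta_0$ moves with speed at least $N$. The proof of Lemma \ref{sum} shows that the histories with $n$ kicks contribute at most $C^{n+1}AT_1/N=C^{n+1}AT^{2\delta}$ times the product of the norms of their kicks. In particular, $I$ is continuous.

The histories containing a seed or a kick of $Z$ are negligible. Those starting from a pump contribute $O(aT^{2\delta})=o(1)$. Those starting from $\mu$ contribute $O(N^{-2})$ if $n=0$. If $n\ge1$, they gain a factor $1/t_1^0\le T^{-1/3}$ from $\xi_1=\eta_0$, so they are $o(1)$ too.

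To reach $k=0$ from the reservoir, a kick of $U_1$ and a kick of $U_2$ are both needed. The histories with three or more kicks, or with a kick of $U_i-U_i^\lin$, contribute $O(|b|T^{2\delta}L^C\vartheta^3)$. Note that $L^C\vartheta^3=o(\theta^2/W)$.

The remaining histories have the two kicks $e_1$ and $e_2$, in either order. Up to exponentially small tails, they contribute
\[
-b\int_0^\infty\zeta H_1(\zeta)H_2(N\zeta)\,d\zeta,\qquad H_i(\eta)=\eta\,(\fp*u_1^\lin)(\eta),
\]
where $u^\lin$ is taken in direction $i$. By \eqref{pulse}, $H_i/\theta$ equals $\psi_W(\cdot-T_i)$ up to an error which is $O(K^{-2})$ in $L^1$ and $O(K^{-2}/W)$ in $L^\infty$, both with the weight $e^{|\eta-T_i|/2J_i}$. On the support of $\psi_W(N\zeta-T)$ we have $\zeta=T_1+o(1)$. Altogether,
\[
I(b)=-b\,T^{2\delta}\theta^2W^{-1}\big(\psi(0)+O(K^{-2})\big)+o(1).
\]
Thus $I(0)=o(1)$, while $I(-T^{-\delta})\gtrsim T^{3\delta/8}$ for $K$ large. So $I$ takes the value $K^2+\beta/|\bfn|^2$.
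\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $b$ as in Proposition \ref{critical}, and let $f'(t,x,v)=g'(t,x-tv,v)$. By Proposition \ref{datum} and $\mu\gtrsim\omega$, we can fix $N$ so large that
\[
G[f'(1)-\mu](\lambda_1)\le\varepsilon/4,\qquad f'(1)\ge\mu/2 .
\]
Let $Y_\sigma$ and $B_\sigma$ be given by Lemma \ref{bgk} with $\Lambda=K^2|\bfn|^2$. Put $t_\infty=2t_f$ and
\[
f(t_\infty,x,v)=f'(t_\infty,x,v)+\big(B_\sigma(\bfn\cdot x,v\cdot e)-F(v\cdot e)\big)\frac{\omega(v)}{\omega_1(v\cdot e)} .
\]
This function has mass one, and it tends to $f'(t_\infty)$ in some $\cA_r$ as $\sigma\to0$. For small $\sigma\ne0$, Lemma \ref{cont} provides a solution $f$ on $[1,t_\infty]$ with this final value. The function $f(1)$ is analytic, and for $\sigma$ small enough it is positive and satisfies $G[f(1)-\mu](\lambda_1)\le\varepsilon$.

For $t\ge t_\infty$, let $f$ solve the linear Vlasov equation with the stationary potential $Y_\sigma(\bfn\cdot x)$. We check that this potential is the self-consistent one. Let $\bfn^\perp=(N,-1,0,\dots,0)$. Write $f=f_\parallel+f_\perp$, where $f_\parallel$ contains the modes with $k\cdot\bfn^\perp=0$. The evolution preserves this splitting.

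Since $f$ depends on $x$ only through $(x_1,x_2)$, the modes of $f_\parallel$ are integer multiples of $\bfn$. Since $Pg(t_f)$ has no mode with $|k^{(2)}|\ge N$, the only such mode of $f'(t_\infty)$ is $k=0$. Hence the marginal of $f_\parallel(t_\infty)$ in the variables $(\bfn\cdot x,v\cdot e)$ is exactly $B_\sigma$. This marginal solves the one-dimensional Vlasov equation, and $B_\sigma$ is a function of the energy. So the marginal is stationary.

The motion orthogonal to $\bfn$ is free. By the support of $P$, the function $\wh{f_\perp}(t)$ therefore stays supported in
\[
|(\eta+kt)\cdot\bfn^\perp|\le Nt_*+t_f<t_\infty .
\]
On its modes we have $|k\cdot\bfn^\perp|\ge1$. So $\wh{f_\perp}(t,k,0)=0$ for $t\ge t_\infty$.

It follows that $\rho(t,x)=\int B_\sigma(\bfn\cdot x,u)\,du$ for all $t\ge t_\infty$. By Lemma \ref{bgk}, $f$ is a global solution, and its field is $E_\infty=-\bfn\,Y_\sigma'(\bfn\cdot x)\not\equiv0$ for $t\ge t_\infty$.

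It remains to identify the weak limit. The part $f_\perp(t)$ is bounded in $L^2$ and its Fourier support escapes to infinity, so it tends weakly to zero. The part $f_\parallel$ is transported by the flow of $u^2/2+Y_\sigma(y)$, with the transverse velocities as parameters. For small $\sigma$ this flow has the phase portrait of a pendulum. On each family of periodic orbits the frequency is analytic in the action and tends to zero at the separatrix. So its derivative is nonzero almost everywhere. By the Riemann--Lebesgue lemma in action-angle variables, $f_\parallel(t)$ converges weakly to its average along orbits. This average is invariant under the flow and has the marginal $B_\sigma$. It is therefore a steady state with field $E_\infty$.
\end{proof}

\end{document}
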